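\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hmargin=2.7cm,vmargin=3.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\OT}{\cO[[T]]}
\newcommand{\Qbar}{\overline{\Q}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{On the frame property of Gabor systems with\\ Hermite generators of arbitrary order}
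\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gabor system generated by the $n$th Hermite function over a lattice of covolume less than one can fail to be a frame only if the covolume is a fraction $p/q$ with $q-p\le n$. We show that the dependence on $n$ can be removed. For every shape of lattice there is an integer $M$ such that \emph{all} Hermite functions generate frames, unless the covolume is $p/q$ with $q-p$ dividing $M$. For the square lattice one can take $M=1728$. Thus, for each shape, the frame set conjecture holds for all orders simultaneously outside one sequence of densities tending to the critical density. We also exhibit a dense set of rational hyperbolas contained in the frame set of every Hermite function. The proofs are arithmetic and use the reduction of an elliptic curve at the prime divisors of $q-p$.
\end{abstract}

\section{Introduction}

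Let $g\in L^2(\R)$ and let $\Lambda\subset\R^2$ be a lattice of covolume $\vol(\Lambda)$. The Gabor system $\cG(g,\Lambda)=\{e^{2\pi i\omega\,\cdot}g(\cdot-x)\}_{(x,\omega)\in\Lambda}$ is a frame for $L^2(\R)$ if there are $C_1,C_2>0$ with
\[
C_1\|f\|^2\le\sum_{(x,\omega)\in\Lambda}\bigl|\langle f,e^{2\pi i\omega\,\cdot}g(\cdot-x)\rangle\bigr|^2\le C_2\|f\|^2\qquad\text{for all }f\in L^2(\R).
\]
The frame set $\mathscr F(g)$ consists of the pairs $(\alpha,\beta)$ for which $\cG(g,\alpha\Z\times\beta\Z)$ is a frame; see \cite{Gbook} for background. Our windows are the Hermite functions $h_n$, $n\ge0$, the $L^2$-normalized multiples of $e^{\pi x^2}\frac{d^n}{dx^n}e^{-2\pi x^2}$. For them $\vol(\Lambda)<1$ is necessary for the frame property. Fractions $p/q$ are always in lowest terms.

The frame set conjecture \cite{Gmystery} predicted that $\mathscr F(h_n)$ is the whole region $\alpha\beta<1$, except for the hyperbolas $\alpha\beta=p/(p+1)$ when $n$ is odd. Lemvig \cite{L17} and Horst, Lemvig and Videb\ae k \cite{HLV} disproved it for every $n\ge2$. Their counterexamples lie on $\alpha\beta=1/2,1/3,2/3,1/4$. The experiments in \cite{HLV} indicate that the number of counterexamples on each of these hyperbolas grows with $n$, and one would like to know whether they also spread to more and more hyperbolas. Lemvig \cite{L26} has shown that a failure forces $\alpha\beta=p/q$ with $q-p\le n$. This is sharp among polynomial multiples of a Gaussian \cite{UZ}, but it leaves every rational hyperbola undecided once $n$ is large.

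We prove that the obstructions do not spread in this way. By the \emph{shape} of a lattice we mean its class under rotations and dilations. Our main result, Theorem~\ref{thm:main}, attaches to every shape an integer $M\ge1$ such that, for lattices of that shape with $\vol(\Lambda)<1$,
\begin{equation}\label{eq:main}
\cG(h_n,\Lambda)\text{ is not a frame for some }n
\quad\Longrightarrow\quad
\vol(\Lambda)=\frac pq\ \text{ with }\ q-p\mid M .
\end{equation}
In particular, on a ray $\alpha/\beta=\text{const}$ and for any $\varepsilon>0$, only finitely many points with $\alpha\beta\le1-\varepsilon$ are missing from $\bigcap_{n}\mathscr F(h_n)$. On the diagonal $\alpha=\beta$ we can take $M=1728$. A second result, Theorem~\ref{thm:all}, is uniform in the shape as well. If $q-p$ is divisible by a prime power $\ell^k\ge81$ with $k\ge2$, then the entire hyperbola $\alpha\beta=p/q$ lies in every $\mathscr F(h_n)$. Such fractions are dense in $(0,1)$.

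The proofs contain no estimates of Hermite functions. A failure of the frame property produces a family of theta functions whose $n$th derivatives vanish at the origin. We examine this family $\ell$-adically, for a prime $\ell$ dividing $q-p$. On the one hand, the family is so large that no nonzero differential operator of small order annihilates it modulo $\ell$. On the other hand, the $n$th derivative, after normalization, reduces to a differential operator whose order is bounded independently of $n$.

\subsection{Outline of the paper}
In Section~\ref{sec:theta} we derive a differential equation from the failure of the frame property. In Section~\ref{sec:red} we define the \emph{depth} of the $n$th derivative, which is the order of its reduction, and bound it from below by the $\ell$-part of $q-p$. Section~\ref{sec:upper} gives upper bounds, first for arbitrary and then for ordinary reduction. Supersingular primes need a finer analysis and a theorem from transcendence theory; they are treated in Section~\ref{sec:ss}. The results on frames are stated and proved in Section~\ref{sec:frames}.

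\subsection{Related works}
The Gaussian case is due to Lyubarskii \cite{Ly} and to Seip and Wallst\'en \cite{SW}. Gr\"ochenig and Lyubarskii \cite{GL} proved that $\vol(\Lambda)<1/(n+1)$ is sufficient, and Faulhuber, Shafkulovska and Zlotnikov \cite{FSZ} enlarged this region to $\alpha\beta\le n^{-2/3-\varepsilon}$ for large $n$. The obstruction for odd windows was found by Lyubarskii and Nes \cite{LN}. Faulhuber and Petersen \cite{FP} determined $\mathscr F(h_1)$ by a Wronskian method, which \cite{L26} extends to higher orders. Liehr, Shafkulovska and Taylor \cite{LST} treated $h_1$ on general lattices of rational density by means of theta functions. Corollary~\ref{cor:rational} below is the Hermite case of \cite{L26}, for general lattices. It is included because its short proof sets up our argument.

Several of our tools have a history in number theory. Congruences for Taylor coefficients of elliptic functions go back to Hurwitz and were developed by Katz \cite{Ka}. The dominant term argument in Lemma~\ref{lem:dom} is in the spirit of Robba's index theory \cite{Ro}. The dominance of one term of $\log\sigma$ in Proposition~\ref{prop:exp} reflects the radius of convergence of the sigma function at supersingular primes, found by Bannai, Kobayashi and Yasuda \cite{BKY}. The one deep arithmetic result that we use is a theorem of Bost and K\"unnemann \cite{BK}, which extends work of Bertrand.

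\section{Hermite functions and theta functions}\label{sec:theta}

\subsection{Theta functions}
For $\nu>0$ let $\cF_\nu$ be the space of entire functions $F$ with $|F(z)|e^{-\pi\nu|z|^2/2}$ bounded. The shifts
\[
(W^\nu_xF)(z)=F(z+x)\,e^{-\pi\nu\bar xz-\pi\nu|x|^2/2},\qquad x\in\C,
\]
act isometrically on $\cF_\nu$ and satisfy
\begin{equation}\label{eq:W}
W^\nu_xW^\nu_y=e^{\pi i\nu\im(\bar xy)}W^\nu_{x+y},\qquad
W^{\nu+\nu'}_x(F_1F_2)=W^\nu_xF_1\cdot W^{\nu'}_xF_2 .
\end{equation}
A \emph{theta function} of weight $\nu$ for a lattice $\Gamma\subset\C$ is a joint eigenfunction in $\cF_\nu$ of the $W^\nu_\gamma$, $\gamma\in\Gamma$. It has $\nu\vol(\Gamma)$ zeros modulo $\Gamma$.

Let $\sigma,\zeta,\wp,g_2,g_3$ be the Weierstrass functions and invariants of $\Gamma$. The $\R$-linear extension of the quasi-period map has the form
\[
\eta(x)=s_\Gamma\,x+\pi\bar x/\vol(\Gamma),
\]
which defines the number $s_\Gamma$. Then $\sigma(z)e^{-s_\Gamma z^2/2}$ is a theta function of weight $1/\vol(\Gamma)$. A theta function with zeros $z_1,\dots,z_L$ modulo $\Gamma$ is a constant multiple of
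\begin{equation}\label{eq:product}
e^{-Ls_\Gamma z^2/2}\prod_{i=1}^L\sigma(z-z_i)\,e^{\eta(z_i)z}.
\end{equation}

\subsection{A differential equation}
Let $\Lambda$ have covolume $\delta\in(0,1)$. Put
\[
\lambda=\frac{1-\delta}{\delta},\qquad \Omega=\{x-i\omega:(x,\omega)\in\delta^{-1}\Lambda\}.
\]
Let $\theta$ be the theta function of weight $\delta$ for $\Omega$ whose zero set is $\Omega$; it is unique up to a constant. For $S\in\cF_{1-\delta}$ put
\[
F_S(z,u)=\theta(z-\lambda u)\,S(z+u).
\]
Since $\delta\lambda=1-\delta$, the function $F_S(\cdot,u)$ equals $W^\delta_{-\lambda u}\theta\cdot W^{1-\delta}_uS$ up to a nonzero constant. Let $\cS$ be the space of all $S\in\cF_{1-\delta}$ with
\begin{equation}\label{eq:ode}
\partial_z^nF_S(0,u)=0\qquad\text{for all }u\in\C .
\end{equation}
This is a linear differential equation of order $n$ for $S$, a bracket of Hirota or Rankin--Cohen type. Hence $\dim\cS\le n$.

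\begin{lemma}\label{lem:ode}
If $\cG(h_n,\Lambda)$ is not a frame, then $\cS\ne0$.
\end{lemma}

\begin{proof}
For a window in the Feichtinger algebra $M^1$, the frame property is equivalent to the injectivity on $\ell^\infty$ of the synthesis operator over the adjoint lattice $\delta^{-1}\Lambda$ \cite[Theorem 3.1]{Gwithout}. The Bargmann transform maps $h_n$ to a multiple of $z^n$, and $M^1$ onto the entire functions $F$ with $|F|e^{-\pi|z|^2/2}$ integrable. Up to phases, it turns time-frequency shifts into the operators $W^1_x$ \cite{Gbook}. So there is a bounded sequence $(c_\mu)_{\mu\in\Omega}\neq0$ with
\[
\sum_{\mu\in\Omega}c_\mu\,(W^1_\mu F)^{(n)}(0)=0
\]
for all such $F$.

Write $W^\delta_\mu\theta=\chi(\mu)\theta$, and take $F=W^\delta_{-\lambda u}\theta\cdot W_u^{1-\delta}e_y$ with $e_y(z)=e^{yz}$. When $W_\mu$ is moved past the two shifts by \eqref{eq:W}, the two phases cancel. Therefore
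\[
S_y=\sum_{\mu\in\Omega}c_\mu\chi(\mu)\,W^{1-\delta}_\mu e_y\in\cF_{1-\delta}
\]
satisfies \eqref{eq:ode}. For $y=\pi(1-\delta)\bar z$, the number $e^{-yz}S_y(z)$ is an absolutely convergent Fourier series in $z$ with coefficients $c_\mu\chi(\mu)e^{-\pi(1-\delta)|\mu|^2/2}$. Hence some $S_y$ is nonzero.
\end{proof}

\begin{corollary}[cf.\ \cite{L26}]\label{cor:rational}
If $\cG(h_n,\Lambda)$ is not a frame, then $\delta=p/q$ with $q-p\le n$.
\end{corollary}

\begin{proof}
Replacing $u$ by $u+\gamma$ in \eqref{eq:ode} shows that $\cS$ is invariant under $W^{1-\delta}_\gamma$ for $\gamma\in\lambda^{-1}\Omega$. For a basis of this lattice, the commutator of the two operators is the scalar $e^{\pm2\pi i/\lambda}$. Taking determinants on $\cS$ gives $\lambda^{-1}\dim\cS\in\Z$. So $\delta=p/q$ is rational, $\lambda^{-1}=p/(q-p)$, and $q-p$ divides $\dim\cS$.
\end{proof}

\emph{From now on until Section~\ref{sec:frames} we assume that $\cG(h_n,\Lambda)$ is not a frame.} We write
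\[
\delta=p/q,\qquad r=q-p,\qquad \lambda=r/p,\qquad \Gamma=p\,\Omega,\qquad E=\C/\Gamma .
\]
The shape of $\Gamma$ depends only on that of $\Lambda$. The Weierstrass functions refer to $\Gamma$, so $\theta(z)$ is $\sigma(pz)$ times the exponential of a quadratic polynomial. Note that $(1-\delta)\vol(\Gamma)=rp$.

Since $\Gamma=r\lambda^{-1}\Omega$, the operators $W^{1-\delta}_\gamma$ with $\gamma\in\Gamma$ commute with all those with $\gamma\in\lambda^{-1}\Omega$. Fix one of their joint eigenspaces $\cS_0\subset\cS$. For $0\ne S\in\cS_0$, the function $F_S(\cdot,u)$ is a theta function for $\Gamma$ with $pq$ zeros, and its eigenvalues do not depend on $S$ or $u$. By Abel's theorem, the sum of its zeros is a point
\[
P\in E
\]
that does not depend on $S$ or $u$ either.

Replacing $(z,u)$ by $(cz,cu)$ with $c\in\C^\times$ preserves \eqref{eq:ode} and all products of a weight and a covolume. We rescale in this way freely.

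\section{Reduction at a prime divisor of $q-p$}\label{sec:red}

Let $\ell$ be a prime dividing $r$, and let $N$ be the largest power of $\ell$ dividing $r$. Then $\ell\nmid pq$. We identify $\C$ with $K=\Qbar_\ell$ by a field isomorphism $\iota$. Any embedding of a countable subfield of $\C$ into $K$ extends to such an $\iota$, and later we shall exploit this freedom. Only algebraic identities and formal Taylor series are transported by $\iota$. Let $v$ be the valuation of $K$ with $v(\ell)=1$, let $\cO$ be its ring of integers and $\fm$ the maximal ideal. Congruences of power series are meant coefficientwise.

\subsection{Elliptic curves and their formal groups}
We use standard facts from \cite[Chapters III--V, VII]{Si}. After rescaling, $E$ has a Weierstrass equation over $\cO$ with good or multiplicative reduction and with invariant differential $dz$. Its coordinates are $X=\wp+\text{const}$ and $Y$. The group $\hat E$ of points reducing to the origin is identified with $\fm$ by $T=-X/Y$. Let $\Delta\subset\C$ be the preimage of $\hat E$; the group $\C/\Delta$ is infinite. We have
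\[
z=\sum_{m\ge1}\omega_m\frac{T^m}{m},\qquad \omega_m\in\cO,\quad\omega_1=1,
\]
and we regard Taylor series in $z$ as elements of $K[[T]]$. The derivation $D=d/dz$ preserves $\OT$, and
\begin{equation}\label{eq:hasse}
D^\ell\equiv AD\pmod\ell\quad\text{on }\OT,\qquad A=\omega_\ell .
\end{equation}
Indeed, $D^\ell$ is an invariant derivation modulo $\ell$, and $D^\ell T(0)\equiv\omega_\ell$. The reduction is supersingular if $A\in\fm$. Otherwise the formal group has height one.

Each rational function that occurs is defined over a finite extension of $\Q_\ell$, so Weierstrass preparation and division apply to its expansion.

\begin{lemma}\label{lem:unit}
\emph{(i)} If $x\notin\Delta$, then $X(z-x)\in\OT$.

\emph{(ii)} A rational function on $E$ whose divisor does not meet $\hat E$ is a constant times a unit of $\OT$. The same holds, in two variables, on a product of two curves with good reduction.
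\end{lemma}

\begin{proof}
Work over a finite extension of $\Q_\ell$. The local ring of the model at the origin of the special fibre is regular. In (ii), the closure of the divisor misses this point, so the function is a constant times a unit of the local ring. In (i), the same reasoning for the polar divisor shows that a nonzero multiple of $X(z-x)$ lies in $\OT$. Its values on $\hat E$ are integral, hence so are its coefficients.
\end{proof}

The next lemma is classical.

\begin{lemma}\label{lem:cartier}
Suppose that the reduction is supersingular. Then the coefficient of $T^{\ell-1}dT$ in $X\,dz$ is a unit. For $x\notin\Delta$, the corresponding coefficient of $X(z-x)\,dz$ is congruent to it modulo $\fm$.
\end{lemma}

\begin{proof}
Work on the reduced curve. The Cartier operator sends $X\,dz$ to a regular differential $c\,dz$, and $c^\ell$ is the coefficient in question. It commutes with translations, which gives the second claim.

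Suppose $c=0$. The Cartier operator also kills $dz$, so $dz=df_1$ and $X\,dz=df_2$ with $f_1,f_2$ regular away from the origin. After subtracting $\ell$th powers, their polar parts are $c_1T^{-\ell}$ and $c_2T^{-\ell}-T^{-1}$, where $c_1\ne0$. Then $c_1f_2-c_2f_1$ has a single simple pole, which is impossible.
\end{proof}

\subsection{The depth of the $n$th derivative}
Choose a subgroup $G\subset\hat E$ of order $N$, and let $\Gamma'\subset\Delta$ be its preimage. Put
\[
E'=\C/\Gamma',\qquad G'=N^{-1}\Gamma/\Gamma'\subset E'.
\]
We have $\Gamma'\subset N^{-1}\Gamma\subset\lambda^{-1}\Omega$, and $(1-\delta)\vol(\Gamma')=rp/N$ is an integer. So the $W^{1-\delta}_\gamma$ with $\gamma\in\Gamma'$ commute, and $\cS_0$ contains a theta function $S$ for $\Gamma'$. Write $F=F_S$, and let $\xi_1,\xi_2,\dots$ be the zeros of $S$ modulo $\Gamma'$.

Choose $u_0$ such that $ru_0$ lies neither in $\Delta$ nor in any $r\xi_i+\Delta$. Then
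\begin{equation}\label{eq:nozero}
F(z,u_0+u)\ne0\qquad\text{for }z\in\Delta,\ u\in\Delta+N^{-1}\Gamma .
\end{equation}
Define
\[
w(z)=\frac{F(z,u_0)}{F(0,u_0)},\qquad y=\frac{Dw}{w},\qquad \Phi_n(f)=D^n(wf)(0)\quad(f\in K[[T]]).
\]
The zeros $z_1,\dots,z_{pq}$ of $w$ lie outside $\Delta$. By \eqref{eq:product} and Lemma~\ref{lem:unit},
\[
Dy=b+\gamma,\qquad b=pq\,(X-\wp-s_\Gamma)\in K,\qquad \gamma=-\sum_iX(z-z_i)\in\OT .
\]
Writing $\gamma\,dz=\sum_m\gamma_mT^{m-1}dT$ and $a=y(0)$, we get
\begin{equation}\label{eq:y}
y=a+\sum_{m\ge1}(b\,\omega_m+\gamma_m)\frac{T^m}{m},\qquad\gamma_m\in\cO .
\end{equation}
If the reduction is supersingular, then $\gamma_\ell$ is a unit, by Lemma~\ref{lem:cartier} and because $\ell\nmid pq$.

The functional $\Phi_n$ is nonzero and vanishes on $T^{n+1}K[[T]]$. We define $\depth\Phi_n$ as the largest $m$ at which $v(\Phi_n(T^m))$ is minimal. Equivalently, if $\Phi_n$ is scaled so that it maps $\OT$ onto $\cO$, the depth is the order of its reduction modulo $\fm$.

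\begin{proposition}\label{prop:lower}
We have $\depth\Phi_n\ge N$.
\end{proposition}

\begin{proof}
The transformation laws of $\theta$ and $S$ show that
\[
R(z,u)=\frac{F(z,u_0+u)\,F(0,u_0)}{F(z,u_0)\,F(0,u_0+u)}
\]
is a rational function on $E\times E'$, and that
\[
R(g,c)=\exp\bigl(2\pi i\,rp\,\im(\bar gc)/\vol(\Gamma)\bigr)\qquad(g\in G,\ c\in G').
\]
Since $rp/N$ is prime to $\ell$, this is a perfect pairing of $G$ and $G'$. So the matrix $(R(g,c))$ is a character table, and its determinant has valuation $\frac N2v(N)$. By \eqref{eq:ode}, the functions $R(\cdot,c)$ lie in the kernel of $\Phi_n$.

Let $P_G=\prod_{g\in G}(T-T(g))$ and $d_G=\sum_{g\ne0}v(T(g))$. The Vandermonde matrix $V_G=(T(g)^m)_{g\in G,\,m<N}$ has determinant of valuation $\frac N2d_G$. We claim that the kernel of $\Phi_n$ in $\OT$ maps onto $\OT/(P_G)$. This proves the proposition: since $P_G\equiv T^N$ modulo $\fm$, a functional of depth less than $N$ would then have zero reduction.

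Suppose first that the height is one. Then $G=\hat E[N]$ and $[N](T)=P_G\cdot\text{unit}$, so $d_G=v(N)$. By \eqref{eq:nozero} and Lemma~\ref{lem:unit}, $R(\cdot,c)\in\OT$. The character table is $V_G$ times the coefficient matrix of the $R(\cdot,c)$ modulo $P_G$. Comparing determinants shows that this coefficient matrix is invertible over $\cO$.

Suppose now that the reduction is supersingular. Then so is that of $E'$, and $\hat E'=\Delta/\Gamma'$ contains $G'$. Let $U$ be the parameter of a good model of $E'$, and $\epsilon\,du$ its invariant differential. The isogenies $\varphi:E\to E'$, $z\mapsto z$, and $\psi:E'\to E$, $u\mapsto Nu$, are given on the formal groups by
\begin{equation}\label{eq:isog}
\varphi(T)=P_G(T)\cdot\text{unit}=\epsilon T+\cdots,\qquad
\psi(U)=P_{G'}(U)\cdot\text{unit}=(N/\epsilon)U+\cdots .
\end{equation}
Hence $d_G+d_{G'}=v(N)$. By \eqref{eq:nozero} and Lemma~\ref{lem:unit}, $R\in\cO[[T,U]]$. Weierstrass division gives
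\[
R\equiv\sum_{j<N}f_j(T)\,U^j\pmod{P_{G'}(U)},\qquad f_j\in\OT .
\]
By Lagrange interpolation, each $f_j$ is a linear combination of the $R(\cdot,c)$, so $\Phi_n(f_j)=0$. The character table equals $V_G\,\mathsf M\,V_{G'}^{\mathsf T}$, where $\mathsf M$ is the coefficient matrix of the $f_j$ modulo $P_G$. Again $\det\mathsf M$ is a unit.
\end{proof}

In the supersingular case the invertibility of $\mathsf M$ also shows that
\begin{equation}\label{eq:nondeg}
R\not\equiv1\pmod{(\fm,T^N,U^N)} .
\end{equation}

\section{Upper bounds for the depth}\label{sec:upper}

Put $\nabla=D+y$, so that $\Phi_n(f)=(\nabla^nf)(0)$. If $y$ is large, we use the Euler identity for the $n$th Taylor coefficient. If $y$ is small, we use a congruence for $\nabla^\ell$.

\subsection{Arbitrary reduction}
For irrational $\rho>0$ and $f=\sum f_mT^m$, let $v_\rho(f)=\min_m(v(f_m)+m\rho)$. For the series below this minimum exists. It is attained at a unique $m$, which we call the \emph{index} of $f$. Both $v_\rho$ and the index are additive on products. Put
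\[
Z(\rho)=\max\{m\ge1:(m-1)\rho\le v(m)\}.
\]

\begin{lemma}\label{lem:dom}
If $v_\rho(y)<-\rho$, then $\depth\Phi_n<2Z(\rho)$.
\end{lemma}

\begin{proof}
The index of the series $z$ is at most $Z(\rho)$, as one sees by comparing with its linear term. The same holds for $y$. For $b\in\cO$ this follows from \eqref{eq:y} and $v_\rho(y)<0$. For $b\notin\cO$ it follows by comparing with the linear term, which has valuation $v(b)+\rho$. So $zy$ has index $m_1\le2Z(\rho)$.

Let $\mu=\min_m(v(\Phi_n(T^m))-m\rho)$, attained at the unique integer $m_0$. Then $\depth\Phi_n\le m_0$. Moreover $v(\Phi_n(f))\ge v_\rho(f)+\mu$, with equality if $f$ has index $m_0$.

Since $w\cdot z\nabla f=zD(wf)$, we have
\[
\Phi_n(zyf)=n\Phi_n(f)-\Phi_n(zDf).
\]
Suppose $m_0\ge m_1$, and take $f=T^{m_0-m_1}$. The left side has valuation exactly $v_\rho(zy)+v_\rho(f)+\mu$. The right side has larger valuation, because $v_\rho(Df)\ge v_\rho(f)-\rho$ and $v_\rho(zy)<v_\rho(z)-\rho\le0$. Hence $m_0<m_1$.
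\end{proof}

Let $m_\ell$ be the least power $\ell^k\ge81$ with $k\ge2$. Thus $m_2=128$, $m_3=81$, $m_5=125$, $m_7=343$, and $m_\ell=\ell^2$ for $\ell\ge11$.

\begin{proposition}\label{prop:general}
We always have $\depth\Phi_n<m_\ell$.
\end{proposition}

\begin{proof}
Put $\kappa=16$ for $\ell=2$, and $\kappa=3\ell+8$ otherwise. Then
\begin{equation}\label{eq:kappa}
(3\ell-1)(\ell+1)<(\ell-1)\kappa .
\end{equation}
Choose an irrational $\rho<1/\kappa$ so close to $1/\kappa$ that $(m-1)\rho\le v(m)$ implies $m-1\le\kappa\,v(m)$. Then $Z(\rho)$ is at most $64,27,25,49$ for $\ell=2,3,5,7$, and at most $3\ell+9$ for $\ell\ge11$. In all cases $2Z(\rho)\le m_\ell$. By Lemma~\ref{lem:dom} we may therefore assume that $v_\rho(y)\ge-\rho$. We show that the depth is then less than $\ell$.

\emph{Rescaling.} The coefficients of $T$ and $T^\ell$ in \eqref{eq:y} give $v(b)\ge-2/\kappa$ and $bA+\gamma_\ell\in\fm$. If $A\in\fm$, then $\gamma_\ell$ is a unit, and so is $bA$. Hence $v(A)\le2/\kappa$ in every case.

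Take $\varpi\in K$ with $v(\varpi)=1/\kappa$. Replace $T,z,D,y,A$ by $T/\varpi$, $z/\varpi$, $\varpi D$, $\varpi y$, $\varpi^{\ell-1}A$. The rescaled formal group is still defined over $\cO$, so \eqref{eq:hasse} remains valid. Now $y\in\OT$ and $v(A)\le(\ell+1)/\kappa$. The depth in the new variable is at least the depth in the old one, so it suffices to bound the former.

\emph{An approximate equation for $\nabla$.} Jacobson's formula
\begin{equation}\label{eq:jacobson}
(D+y)^\ell\equiv D^\ell+y^\ell+D^{\ell-1}(y)\pmod\ell
\end{equation}
gives $\nabla^\ell-A\nabla\equiv B$ modulo $\ell$, where $B=y^\ell+D^{\ell-1}(y)-Ay$. By \eqref{eq:hasse}, $DB\equiv0$ modulo $\ell$, so $B-B(0)\in(\ell,T^\ell)$. Put $\Pi(t)=t^\ell-At-B(0)$. Then
\[
\Pi(\nabla)=B-B(0)+\ell Q,
\]
where $Q$ is a differential operator of order at most $\ell$ that preserves $\OT$.

Let $J=(\sqrt\ell,T^\ell)$. Since $Q$ lowers the order in $T$ by at most $\ell$, we have $\Pi(\nabla)J^k\subset J^{k+1}$. Also $(\Pi(\nabla)f)(0)\in\ell\cO$ for all $f\in\OT$. Therefore
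\begin{equation}\label{eq:gain}
v\bigl((\Pi(\nabla)^kf)(0)\bigr)\ge\max(1,k/2)\qquad(k\ge1,\ f\in\OT).
\end{equation}

\emph{Expansion of $\nabla^n$.} Let $\mu\ge0$ be the least valuation of a root of $\Pi$. Then $\mu\le v(A)/(\ell-1)$, so $(3\ell-1)\mu<1$ by \eqref{eq:kappa}. Write $t^n=\sum_{k\ge0}\pi_k(t)\Pi(t)^k$ with $\deg\pi_k<\ell$. Division by $\Pi$ respects the Gauss norm on the disc $v(t)\ge\mu$. So the coefficients of $\pi_k$ have valuation at least $(n-\ell k-\ell+1)\mu$. By \eqref{eq:gain}, each term with $k\ge1$ in
\[
\Phi_n(f)=\sum_{k\ge0}\bigl(\Pi(\nabla)^k\pi_k(\nabla)f\bigr)(0),\qquad f\in\OT,
\]
has valuation greater than $n\mu$.

Evaluating $t^n$ at a root of $\Pi$ of valuation $\mu$ shows that some coefficient of $\pi_0$ has valuation at most $n\mu$. The matrix $((\nabla^iT^m)(0))_{i,m<\ell}$ is triangular with unit diagonal entries. Hence the term $k=0$ has valuation at most $n\mu$ for some $f=T^m$ with $m<\ell$. It vanishes for $m\ge\ell$. Thus the depth is less than $\ell$.
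\end{proof}

\subsection{Ordinary reduction}

\begin{proposition}\label{prop:ord}
Suppose $b\in\cO$. Then $a\in\cO$. If moreover $\ell\ge5$ and $A$ is a unit, then $\depth\Phi_n<\ell$.
\end{proposition}

\begin{proof}
By \eqref{eq:ode}, $w^{(n)}(0)=0$. This number is a monic polynomial of degree $n$ in $a$. Its coefficients are integer polynomials in the numbers $D^ky(0)\in\cO$, $k\ge1$. Hence $a\in\cO$.

Consider the ring of series $\sum c_mz^m/m!$ with $c_m\in\cO$. It contains $\OT$, $y$ and $w$. Modulo $\ell$ in this ring, $D^\ell$ is a derivation and $y^\ell\equiv a^\ell$. Moreover,
\[
D^2(D^{\ell-1}y-Ay)=(D^\ell-AD)(b+\gamma)\equiv0 .
\]
So \eqref{eq:jacobson} gives $(D^\ell-AD)w\equiv(B_0+B_1z)w$ with constants $B_0,B_1\in\cO$. By \eqref{eq:hasse}, the same congruence holds for $wf$ with $f\in\OT$. Hence the residues $x_m$ of $\Phi_m(f)$ modulo $\fm$ satisfy
\begin{equation}\label{eq:rec}
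x_{m+\ell}=Ax_{m+1}+B_0x_m+B_1m\,x_{m-1}\qquad(m\ge0).
\end{equation}
The initial values $x_0,\dots,x_{\ell-1}$ depend only on $f$ modulo $T^\ell$ and can be prescribed freely. So it suffices to find one solution of \eqref{eq:rec} with $x_n\ne0$.

Over the residue field, put $\beta=-B_1/A$ and define $H_0=1$ and $H_{m+1}(t)=tH_m(t)+\beta mH_{m-1}(t)$. Explicitly,
\[
H_m(t)=\sum_k\frac{m!}{2^kk!\,(m-2k)!}\,\beta^kt^{m-2k}.
\]
Thus $H_\ell=t^\ell$, and the recursion gives $H_{m+\ell}=t^\ell H_m$. It follows that $x_m=H_m(t)$ solves \eqref{eq:rec} for each of the $\ell$ distinct roots $t$ of $t^\ell-At-B_0$.

Suppose $H_n$ vanishes at all these roots. Then so does $tH_j(t)$, where $0\le j<\ell$ and $j\equiv n$ modulo $\ell$. This forces $j=\ell-1$ and $tH_{\ell-1}(t)=t^\ell-At-B_0$. As $\ell\ge5$, the coefficient of $t^{\ell-2}$ gives $\beta=0$. Then $A=0$ in the residue field, a contradiction.
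\end{proof}

\section{Supersingular primes}\label{sec:ss}

The goal of this section is to show that the following situation cannot occur.
\begin{itemize}
\item[(S)] The numbers $g_2,g_3,s_\Gamma$ are algebraic, and $\ell\ge7$. Under a given embedding $\Qbar\to K$ they are integers of an unramified extension of $\Q_\ell$, the discriminant $g_2^3-27g_3^2$ is a unit, and the reduction is supersingular.
\end{itemize}
Assume (S), and consider only those $\iota$ that extend the given embedding. We use the model $X=\wp$, $Y=\wp'/2$. Then $T$ is an odd function of $z$, and $b=-pq\,s_\Gamma\in\cO$. Since the extension is unramified, $A\in\ell\cO$, and $D^\ell\equiv0$ modulo $\ell$.

The Laurent series $\gamma^0=D^2\log(\sigma/T)=-X-D^2\log T$ has integral coefficients and no pole. So
\begin{equation}\label{eq:y0}
y^0:=D\log(\sigma/T)=\sum_{m\ge1}\gamma^0_m\frac{T^m}{m},\qquad\gamma^0_m\in\cO .
\end{equation}
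The $\gamma_m^0$ lie in the unramified extension, and $\gamma^0_\ell$ is a unit by Lemma~\ref{lem:cartier}.

\subsection{The sum of the zeros is a torsion point}
We use the following theorem of Bost and K\"unnemann \cite[\S0.4 and \S3]{BK}. \emph{Let $L$ be a line bundle on a smooth projective geometrically connected variety over a number field. Suppose that $L$ has an algebraic connection, defined over this field, whose monodromy at some complex embedding is unitary. Then $L$ is torsion.}

\begin{lemma}\label{lem:torsion}
Under \emph{(S)}, $w$ is a unit of $\OT$ times $w_0:=(\sigma/T)^{pq}e^{bz^2/2}$.
\end{lemma}

\begin{proof}
For $x\in\C$ let $e_x(z)=\sigma(z-x)e^{\eta(x)z}/\sigma(z)$. Up to a constant, $e_x$ depends only on $x$ modulo $\Gamma$. Under $\Gamma$ it has constant multipliers of modulus one, and $e_xe_{x'}/e_{x+x'}$ is elliptic. Remove the zeros and poles in $\hat E$ by putting
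\[
\tilde e_x=Te_x\quad(x\notin\Delta),\qquad
\tilde e_x=\frac{Te_x}{T-T(x)}\quad(x\in\Delta).
\]
By Lemma~\ref{lem:unit}, the map $x\mapsto\tilde e_x$ is a homomorphism modulo constants and units of $\OT$. Let $a(x)$ be the logarithmic derivative of $\tilde e_x$ at $0$. It is additive modulo $\cO$. With $\zeta^*=\zeta-\eta$,
\begin{equation}\label{eq:ax}
a(x)=-\zeta^*(x)\quad(x\notin\Delta),\qquad
a(x)=-\zeta^*(x)+1/T(x)\quad(x\in\Delta\setminus\Gamma).
\end{equation}

Let $x_0$ represent $P$. By \eqref{eq:product}, $w$ is a constant times a unit times $w_0\tilde e_{x_0}$. Proposition~\ref{prop:ord} therefore gives
\begin{equation}\label{eq:allplaces}
a(x_0)\in\cO\qquad\text{for every }\iota .
\end{equation}
Here we use that $P$ was fixed before $\iota$ was chosen. It suffices to show that $P$ has finite order $m$ prime to $\ell$. For then $\tilde e_{x_0}^{\,m}$ is a constant times a unit, and so is its $m$th root. We may assume $P\ne0$.

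\emph{Step 1: $P$ and $\zeta^*(x_0)$ are algebraic.} If $\zeta^*(x_0)$ were transcendental over $\Qbar(P)$, we could make it arbitrarily large by changing $\iota$, while keeping $\iota(P)$ fixed. This contradicts \eqref{eq:ax} and \eqref{eq:allplaces}. So $\zeta^*(x_0)$ is algebraic over $\Qbar(P)$, of degree $d$, say.

Suppose that $P$ is not algebraic. Then $\Qbar(P)$ is the function field of $E$ over $\Qbar$, and the trace of $\zeta^*(x_0)$ is a rational function $f$ on $E$. Every non-algebraic point of $E(K)$ is $\iota(P)$ for some $\iota$, and all conjugates of $\zeta^*(x_0)$ occur. Hence, at these points, $f$ is integral outside $\hat E$ and $f-d/T$ is integral in $\hat E$. Such points are dense in $E(K)$. So $f$ has a single simple pole, which is impossible.

\emph{Step 2: $P$ is torsion.} By the addition formula for $\zeta$,
\[
\frac{de_{x_0}}{e_{x_0}}=\Bigl(\frac12\,\frac{\wp'(z)+\wp'(x_0)}{\wp(z)-\wp(x_0)}-\zeta^*(x_0)\Bigr)dz .
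\]
By Step 1, this differential is defined over a number field. It defines a connection on the line bundle of the divisor $(P)-(0)$, whose monodromy is given by the multipliers of $e_{x_0}$. The theorem of Bost and K\"unnemann shows that $P$ is torsion.

\emph{Step 3: the order of $P$ is prime to $\ell$.} Otherwise, some multiple $c$ of $P$ has order $\ell$, and $a(c)\in\cO$. The point $c$ lies in $\hat E$. Modulo $\ell$, the series $[\ell](T)$ is $T^{\ell^2}$ times a unit, so $v(T(c))=1/(\ell^2-1)$.

The expansion $\hat\zeta=DT/T+y^0$ of $\zeta$ converges on $\hat E\setminus\{0\}$. The elliptic function
\[
\zeta((\ell+1)z)-(\ell+1)\zeta(z)
\]
is unchanged if $\zeta$ is replaced by $\zeta^*$, and on $\hat E\setminus\{0\}$ it may be computed with $\hat\zeta$. Evaluating it at $c=(\ell+1)c$ gives $\zeta^*(c)=\hat\zeta(c)$. Hence $a(c)\equiv-y^0(c)$ modulo $\cO$.

At $c$, a term of \eqref{eq:y0} can have negative valuation only if $\gamma^0_m$ is a unit and $m=\ell i$ with $1\le i\le\ell$. This valuation is $\ell i/(\ell^2-1)-1$ for $i<\ell$, and $1/(\ell^2-1)-1$ for $i=\ell$. These numbers are distinct, and the case $i=1$ does occur. So $a(c)\notin\cO$, a contradiction.
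\end{proof}

\subsection{Periodicity with respect to the order}
We now compute the reduction of $\Phi_n$. In this subsection, a subscript $k$ on a power series denotes its coefficient of $z^k$, which is zero for $k<0$.

\begin{proposition}\label{prop:exp}
Assume \emph{(S)}, and write $n=m(\ell+1)+j$ with $0\le j\le\ell$. There are $C\in K^\times$ and $\beta\in\cO$ such that every $H\in w\,\OT$ has $H_0,\dots,H_\ell\in\cO$ and
\begin{equation}\label{eq:exp}
C\,H_n\equiv H_j+\beta H_{j+1-\ell}\pmod\fm .
\end{equation}
In particular, $\depth\Phi_n=j$.
\end{proposition}

\begin{proof}
For $f\in\OT$ we have $v(D^kf(0))\ge\lfloor k/\ell\rfloor$. Hence
\begin{equation}\label{eq:fk}
v(f_k)\ge-v(\lfloor k/\ell\rfloor!)\ge-\frac{k}{\ell(\ell-1)},\qquad\text{and}\quad f_k\in\cO\ \text{ for }k<\ell^2 .
\end{equation}

Write $\log w_0=\sum_kc_kz^k$, where only even $k\ge2$ occur. Its second derivative lies in $\OT$. So $v(c_k)\ge-1-v(\lfloor k/\ell\rfloor!)$ for all $k$, and $c_k\in\cO$ for $k<2\ell$, $k\ne\ell+1$. By \eqref{eq:y0} and \eqref{eq:fk}, the coefficient $c:=c_{\ell+1}$ has valuation $-1$. Checking the ranges $k<2\ell$, $2\ell\le k<\ell^2$ and $k\ge\ell^2$ separately, we find
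\[
v(c_k)+\frac{k}{2\ell-2}\ge\frac1{\ell-1}\qquad(k\ne\ell+1).
\]
Since $v(i!)\le i/(\ell-1)$, the even series $Q=w_0e^{-cz^{\ell+1}}$ satisfies $v(Q_k)\ge-k/(2\ell-2)$. Moreover, $Q_k\in\cO$ for $k<2\ell$, and $Q_{2\ell}\in\ell^{-1}\cO$.

By Lemma~\ref{lem:torsion}, $H=e^{cz^{\ell+1}}Qf$ with $f\in\OT$. Therefore
\[
\frac{m!}{c^m}H_n=\sum_{i=0}^m\frac{m!}{(m-i)!}\,c^{-i}\,(Qf)_{j+i(\ell+1)} .
\]
The term $i=0$ is $H_j$. A term with $i\ge2$ has valuation at least
\[
i-\frac{j+i(\ell+1)}{2\ell-2}=\frac{i(\ell-3)-j}{2\ell-2}>0 .
\]
Finally, $(Qf)_{j+\ell+1}\equiv Q_{2\ell}f_{j+1-\ell}$ modulo $\cO$, and $f_0=H_0$, $f_1=H_1$. This gives \eqref{eq:exp} with $\beta=mQ_{2\ell}/c$.
\end{proof}

\subsection{The borderline case}
Propositions~\ref{prop:lower} and~\ref{prop:exp} leave only the case $j=N=\ell$. To exclude it, we move the zero of $\theta$ to the origin.

\begin{proposition}\label{prop:ss}
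The situation \emph{(S)} cannot occur.
\end{proposition}

\begin{proof}
Assume (S), so that $j=N=\ell$. We use the notation of \eqref{eq:isog}. Both $\epsilon$ and $r/\epsilon$ lie in $\fm$. Let $X'$ be the first coordinate on $E'$, and put $D'=\epsilon^{-1}\partial_u$.

\emph{Factorization.} Let $\xi_1,\dots,\xi_d$ be the zeros of $S$ in $\hat E'$, with multiplicity. Put
\[
\Theta(z,u)=T(pz-ru),\qquad\Sigma(z,u)=\prod_{i\le d}U(z+u-\xi_i).
\]
On $\hat E\times\hat E'$ the product $\Theta\Sigma$ has the same zeros as $F$. So we can write
\[
F(z,u)=\text{const}\cdot w_1(z)\,w_2(u)\,\Theta\,\Sigma\,\Xi(z,u),
\]
where $w_1(0)=w_2(0)=1$ and $\Xi(z,0)=\Xi(0,u)=1$. The functions $w_1/w$ and $\Xi$ are rational on $E$ and $E\times E'$. By Lemma~\ref{lem:unit} they are units of $\OT$ and $\cO[[T,U]]$.

Let $\Phi(f)$ be the left side of \eqref{eq:exp} for $H=w_1f$. By \eqref{eq:ode}, $\Phi(\Theta\Sigma\Xi)=0$ as a power series in $U$. By \eqref{eq:isog},
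\[
\Theta\equiv[p](T)\pmod{(\fm,U^\ell)},\qquad U(z+u-\xi_i)\equiv U\pmod{(\fm,T^\ell)}\quad(i\le d).
\]
Hence $\Theta\Sigma\equiv U^d\,[p](T)$ modulo $(\fm,T^{\ell+1},U^{d+\ell-1})$. The reduction of $\Phi$ has order $\ell$, so
\begin{equation}\label{eq:kill}
\Phi\bigl([p](T)\,\Xi\bigr)\equiv0\pmod{(\fm,U^{\ell-1})}.
\end{equation}

\emph{The series $\Xi$.} By \eqref{eq:product}, there is a constant $c_0$ with
\[
DD'\log F=c_0+\frac{pr}{\epsilon}X(pz-ru)-\epsilon\sum_iX'(z+u-\xi_i).
\]
At $(z,u_0+u)$, all the $X$- and $X'$-terms are integral power series. Thus $c_0\in\cO$ and $DD'\log R\equiv c_0$ modulo $\fm$. At $(z,u)$, dividing $F$ by $\Theta\Sigma$ replaces $X$ by the integral series $X+D^2\log T$, and does the same to the $X'$-terms with $i\le d$. Thus also $DD'\log\Xi\equiv c_0$.

Modulo $(T^\ell,U^\ell)$, the variables $z$ and $\epsilon u$ are integral coordinates. Both $R$ and $\Xi$ equal $1$ on the two axes. Integrating and exponentiating, which involves no division by $\ell$ in this range, we obtain
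\[
R\equiv\Xi\equiv\sum_{i<\ell}\frac{(c_0\,z\,\epsilon u)^i}{i!}\pmod{(\fm,T^\ell,U^\ell)}.
\]
By \eqref{eq:nondeg}, $c_0$ is a unit.

\emph{Conclusion.} By \eqref{eq:kill}, the reduction of $\Phi$ kills $[p](T)z^i$, truncated modulo $T^{\ell+1}$, for $1\le i\le\ell-2$. These series vanish to second order at the origin. So \eqref{eq:exp} shows that the coefficients of $z^2,\dots,z^{\ell-1}$ in $w_1[p](T)$ lie in $\fm$. Hence the coefficients of $z,\dots,z^{\ell-2}$ in $\log\bigl(w_1[p](T)/pz\bigr)$ lie in $\fm$.

On the other hand, $w_1[p](T)$ is a constant times $\theta(z)S(z)/\Sigma(z,0)$. The second derivative of $\log(S/\Sigma(\cdot,0))$ lies in $K+\epsilon^2\OT$, so its coefficients of $z^4$ and $z^6$ lie in $\fm$. It remains to compare with
\[
\log\frac{\sigma(pz)}{pz}=-\frac{g_2}{240}p^4z^4-\frac{g_3}{840}p^6z^6-\cdots .
\]
We get $g_2\in\fm$, and also $g_3\in\fm$ if $\ell\ge11$. For $\ell\ge11$ this contradicts good reduction. For $\ell=7$ it contradicts supersingularity, since the curve with $j$-invariant $0$ is ordinary in characteristic $7$.
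\end{proof}

\section{Frames for Hermite functions of all orders}\label{sec:frames}

\subsection{Lattices of arbitrary shape}

\begin{theorem}\label{thm:all}
Let $\vol(\Lambda)=p/q<1$. If $q-p$ is divisible by a prime power $\ell^k\ge81$ with $k\ge2$, then $\cG(h_n,\Lambda)$ is a frame for every $n\ge0$.
\end{theorem}

\begin{proof}
Otherwise Propositions~\ref{prop:lower} and~\ref{prop:general} give $m_\ell\le N\le\depth\Phi_n<m_\ell$.
\end{proof}

For example, the fractions $p/(p+2^k)$ with $p$ odd and $k\ge7$ satisfy the hypothesis. They are dense in $(0,1)$.

\subsection{Lattices of a given shape}

\begin{theorem}\label{thm:main}
For every shape there is an integer $M\ge1$ with the following property. Let $\Lambda$ have this shape and $\vol(\Lambda)<1$. Then $\cG(h_n,\Lambda)$ is a frame for every $n\ge0$, unless $\vol(\Lambda)=p/q$ with $q-p$ dividing $M$.
\end{theorem}

\begin{proof}
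Suppose that $\cG(h_n,\Lambda)$ is not a frame. By Corollary~\ref{cor:rational}, $\vol(\Lambda)=p/q$. We shall find a finite set $\mathcal P$ of primes, depending only on the shape, that contains every prime divisor of $q-p$. Theorem~\ref{thm:all} then shows that we can take
\begin{equation}\label{eq:M}
M=\prod_{\ell\in\mathcal P}m_\ell/\ell .
\end{equation}
Let $\ell$ divide $q-p$. If the $j$-invariant of $\Gamma$ is algebraic, rescale $\Gamma$ so that $g_2,g_3$ are algebraic. If not, rescale it so that $g_2=g_3=:g$, a transcendental number. In both cases we fix one such normalization for the given shape.

\emph{Case 1: $j$ is transcendental.} Either $s_\Gamma$ is transcendental over $\Q(g)$, or $f(g)s_\Gamma$ is integral over $\Z[g]$ for some nonzero $f\in\Z[t]$. In the first case put $f=1$. Let $\mathcal P$ consist of $2$, $3$ and the primes modulo which $f$ vanishes identically.

Suppose $\ell\notin\mathcal P$. Choose $\iota(g)$ to be a transcendental element of $\cO$ for which $f(g)$ is a unit and $E$ has good ordinary reduction. This excludes only finitely many residue classes. Then $\iota(s_\Gamma)$ is, or can be chosen to be, integral. So $b\in\cO$, and Proposition~\ref{prop:ord} contradicts Proposition~\ref{prop:lower}.

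\emph{Case 2: $j$ is algebraic and $s_\Gamma$ is transcendental.} Fix $\iota$ on $\Qbar$, and take a model as in Section~\ref{sec:red} that is defined over $\Qbar$. Then $b$ is transcendental, and we can extend $\iota$ so that $v(b)<-4$. For irrational $\rho\in(1,2)$ we have $Z(\rho)=1$ and $v_\rho(y)\le v(b)+\rho<-\rho$. Lemma~\ref{lem:dom} gives $\depth\Phi_n\le1$, contradicting Proposition~\ref{prop:lower}. So here $\mathcal P=\emptyset$.

\emph{Case 3: $j$ and $s_\Gamma$ are algebraic.} Let $\mathcal P$ consist of $2,3,5$, the primes that ramify in $\Q(g_2,g_3,s_\Gamma)$, and the primes above which one of $g_2$, $g_3$, $s_\Gamma$, $(g_2^3-27g_3^2)^{-1}$ fails to be integral.

Suppose $\ell\notin\mathcal P$. If the reduction is ordinary, then Proposition~\ref{prop:ord} contradicts Proposition~\ref{prop:lower}. If it is supersingular, then (S) holds, contradicting Proposition~\ref{prop:ss}.
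\end{proof}

\begin{corollary}\label{cor:explicit}
One can take $M=2^6\cdot3^3=1728$ for the square lattice, and $M=2^6\cdot3^3\cdot5^2$ for the hexagonal lattice. In particular, if $\alpha<1$, then $(\alpha,\alpha)\in\mathscr F(h_n)$ for all $n$, unless $\alpha^2=p/q$ with $q-p\mid1728$.
\end{corollary}

\begin{proof}
In both cases $s_\Gamma=0$ by rotational symmetry. We can take $(g_2,g_3)=(4,0)$ and $(0,4)$, respectively. Case 3 gives $\mathcal P=\{2,3,5\}$. The square lattice has ordinary reduction at $5$, so Proposition~\ref{prop:ord} removes this prime. Now use \eqref{eq:M}.
\end{proof}

\subsection{The remaining densities}
Some exceptional values must remain. By \cite{LN}, every covolume with $q-p=1$ is exceptional for odd $n$ on rectangular lattices, so the exceptional densities do accumulate at $1$. The counterexamples of \cite{L17,HLV} have $q-p\in\{1,2,3\}$. The following example shows that the restriction $\ell\ge7$ in (S) cannot be dropped.

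\begin{remark}
Let $\Lambda$ be hexagonal with covolume $1/6$, and let $\sigma,\wp$ now belong to the lattice $\Omega$ of covolume $6$. For $x\in\Omega/6$, the function $W^1_x\sigma^6$ is a linear combination of the products of $\sigma^6$ with $1,\wp,\wp',\wp^2,\wp\wp',\wp^3$. By the sixfold symmetry, these products lie in $z^k\C[[z^6]]$ for $k=6,4,3,2,1,0$, respectively. Hence $(W_x^1\sigma^6)^{(n)}(0)=0$ whenever $n\equiv5$ modulo $6$. For these $n$ the analysis operator is not injective on $M^\infty$, so $\cG(h_n,\Lambda)$ is not a frame \cite[Theorem 3.1]{Gwithout}. Here $q-p=5$, which is a supersingular prime for the hexagonal lattice.
\end{remark}

We have not optimized the constants, and we do not determine which divisors of $M$ actually occur. The method gives no frame bounds. It also remains open whether $M$ can be chosen independently of the shape. By Theorem~\ref{thm:all}, this is now a question only about the large primes that divide $q-p$ exactly once.

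\end{document}
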